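\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\title[Embedded Willmore tori in $S^3$]{The construction of non-equivariant embedded
Willmore tori in $S^3$ from spectral data.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ct}{\mathbb{C}^\times}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\caW}{\mathcal{W}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sp}{\mathrm{Span}}
\newcommand{\e}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
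\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}
\begin{abstract}
Heller and Pedit conjectured, by analogy with the Lawson conjecture, that every embedded
constrained Willmore torus in $S^3$ is invariant under a one parameter group of M\"obius
transformations. We show that this fails already for unconstrained Willmore tori. In fact
embedded Willmore tori with no continuous symmetry occur in families of arbitrarily large
dimension modulo M\"obius transformations. They are obtained by dressing a seed close to the
cylinder over a free elastic curve, using hyperelliptic spectral curves of any genus.
\end{abstract}
\maketitle

\section{Introduction}

An immersion $f:M\to S^3$ of a compact surface is called \emph{Willmore} when it is critical
for the energy $\int_M(H^2+1)\,dA$, and \emph{constrained Willmore} when it is critical for
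those variations which fix the conformal structure. Both conditions are M\"obius invariant.
The surface is called \emph{equivariant} when its image is preserved by a non-trivial one
parameter group of M\"obius transformations.

For several related variational problems an embedded torus is obliged to have a continuous
symmetry. Brendle \cite{Bre} proved Lawson's conjecture that the only embedded minimal torus in
$S^3$ is the Clifford torus, and Andrews \& Li \cite{AndL} showed that embedded constant mean
curvature tori in $S^3$ are rotational. Recently Luo, Ma \& Yin \cite{LuoMY} obtained the
analogue of Brendle's theorem for minimal Lagrangian tori in $\CP^2$. Heller \& Pedit
\cite[Conjecture 3]{HelP} proposed an extension of the first two results, which they named the
\emph{constrained Willmore Lawson conjecture}: every embedded constrained Willmore torus in
$S^3$ should be equivariant.

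The known examples support this. Pinkall's embedded Willmore tori \cite{Pin} are invariant
under the Hopf action. The tori of Ferus \& Pedit \cite{FerP}, of Heller \cite{Hel} and of
Heller \& Ndiaye \cite{HelN} are also equivariant. Non-equivariant Willmore tori can be obtained
from minimal surfaces in space forms (see, for example, \cite{BabB}), but we know of none among
these which has been shown to be embedded. Constrained Willmore tori are known to be
algebro-geometric \cite{Boh}, yet the problem of finding examples which are neither equivariant
nor of constant mean curvature is still raised in \cite{HelP}.

Our purpose is to disprove the conjecture, with no use of the conformal constraint.
\begin{thm}\label{thm:main}
For every integer $m\geq 0$ there is a lattice $\Gamma\subset\C$ and a smooth family of
conformal Willmore embeddings $\C/\Gamma\to S^3$, parameterised by an $m$-dimensional ball, for
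which:
\begin{enumerate}
\item no member of the family is equivariant;
\item no two members have M\"obius congruent images;
\item no member is M\"obius congruent, even locally, to a surface of constant mean curvature in
a space form.
\end{enumerate}
For each $m$ there are such families with arbitrarily large Willmore energy.
\end{thm}

Large families of \emph{immersed} tori are familiar in integrable surface geometry
\cite{ErcKT,Jag,CarM}. One finds them by perturbing a spectral curve until certain frequencies
become rational. The surface then closes only after covering the unperturbed one many times,
so this method gives no control over self-intersections. We avoid the covering by working close
to a surface which does not close at all, namely the cylinder in $\R^3$ over a periodic free
elastic curve. This is a corrugated plane, and nearby surfaces curl up into corrugated tori which
are very large compared with the corrugations. Their frequencies need only lie in a very fine
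lattice, so they can be made to close after a single circuit.

Our use of dressing and spectral data follows the treatment by Hunter \& McIntosh \cite{HunM} of Hamiltonian
stationary Lagrangian tori in $\CP^2$, with which our method shares three ideas: (i) the solution to be
dressed may be a degenerate one, outside the class of surfaces being sought; (ii) one should
work with the associative algebra generated by the polynomial Killing fields; (iii) double
periodicity is a condition on the spectral curve alone, leaving a torus of phases free. The
second is essential here. All the eigenvalues of our Killing field vanish at the point where the
cylinder is reconstructed, but its cube supplies two fields $A_\pm$ which stay independent there.
These generate the translations of the corrugated plane and, after perturbation, the rotations
which close it up.

Two further tools are borrowed. The local model used to open a slit in \S\ref{sec:dress} is of
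the kind used for Riemann--Hilbert problems with constant jumps in \cite{DeiIZ}. The polynomial
identity in \S\ref{sec:double} comes from the theory of isoperiodic deformations
\cite{GriS,CarS}. We prove what we need of both, and the factorisation behind the dressing
construction is given in appendix \ref{app:factor}.

\smallskip\noindent
\textit{Notational conventions.}
We give $\R^{4,1}$ a basis $e_0,e_1,e_2,e_3,e_\infty$ in which $e_1,e_2,e_3$ are orthonormal and
perpendicular to the null vectors $e_0,e_\infty$, with $\ip{e_0}{e_\infty}=-1$. The form is
extended bilinearly to $\C^5$, and $(a\wedge b)v=\ip{a}{v}b-\ip{b}{v}a$. The sphere $S^3$ is the
space of real null lines. We identify $v\in\R^3=\Sp\{e_1,e_2,e_3\}$ with
$[e_0+v+\frac12|v|^2e_\infty]$, so that $\exp(v\wedge e_\infty)$ is translation by $v$.
Conjugation by the reflexion in $e_3^\perp$ is denoted by $\tau$. The spectral parameter is
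$\lambda=e^{it}\in\Ct\subset\Ci$. We regard $\sin t,\cos t$ as Laurent polynomials in $\lambda$,
and $dt=d\lambda/i\lambda$. A function $h(\lambda)$ is \emph{real} if
$\overline{h(1/\bar\lambda)}=h(\lambda)$, and a matrix function is \emph{twisted} if
$h(-\lambda)=\tau h(\lambda)$. Finally, $\T=\R/2\pi\Z$.

\section{Willmore surfaces and their loops of flat connexions.}

\subsection{The conformal Gauss map.}
The conformal Gauss map (or mean curvature sphere) of a conformal immersion $f=[Y]:\C\to S^3$ is
the unit vector $n$, unique up to sign, which is perpendicular to
$Y,Y_z,Y_{\bar z},Y_{z\bar z}$. By a classical theorem (see \cite{Bry,BurPP}) $f$ is Willmore
precisely when $n$ is harmonic, that is,
\begin{equation}\label{eq:harmonic}
n_{z\bar z}=-\ip{n_z}{n_{\bar z}}n.
\end{equation}
The loop group form of this condition is due to H\'elein \cite{Hln}. We need a version which
remains valid at umbilic points. Consider $1$-forms on $\C$ of the shape
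\begin{equation}\label{eq:loop}
\alpha_\lambda=\lambda^{-1}(e_3\wedge w)\,dz+\alpha_0+\lambda(e_3\wedge\bar w)\,d\bar z,
\end{equation}
where $\alpha_0$ takes values in $\so(4,1)$, $\alpha_0e_3=0$, and $w$ is a nowhere zero complex
null vector in $e_3^\perp$. There are two families of null $2$-planes in $(e_3^\perp)^\C$, and $w$
lies in exactly one plane of each. As $e_3^\perp$ has signature $(3,1)$, conjugation exchanges the
families. Hence for any such plane $\Pi$ the intersection $\Pi\cap\bar\Pi$ is a real null line.

\begin{lem}\label{lem:willmore}
Suppose $d+\alpha_\lambda$ is flat for all $\lambda$, and let $\Pi$ be a smooth field of null
$2$-planes in $(e_3^\perp)^\C$ containing $w$. Let $|\lambda_0|=1$ and let $F:\C\to SO(4,1)$
satisfy $F^{-1}dF=\alpha_{\lambda_0}$. If $f=F(\Pi\cap\bar\Pi)$ is an immersion then it is
conformal and Willmore, with conformal Gauss map $n=Fe_3$.
\end{lem}
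\begin{proof}
Set $\nabla=d+\alpha_0$. The coefficient of $\lambda^{-1}$ in the curvature gives
$\nabla_{\bar z}w=0$. Write $(e_3^\perp)^\C=S_+\otimes S_-$ in terms of half spinors, labelled so
that $w=\varsigma_+\otimes\varsigma_-$ and $\Pi=\varsigma_+\otimes S_-$. Then
$\nabla_{\bar z}\varsigma_+$ is a multiple of $\varsigma_+$, so $\nabla_{\bar z}$ preserves $\Pi$.

Let $l$ be a real section spanning $\Pi\cap\bar\Pi$ and put $Y=Fl$. Since $l$ is perpendicular to
$e_3,w,\bar w$ we have $Y_{\bar z}=F\nabla_{\bar z}l\in F\Pi$. Thus $Y_{\bar z}$ is null, and it is
perpendicular to both $n$ and $n_z=\lambda_0^{-1}Fw$. It follows that $f$ is conformal and
$\ip{Y_{z\bar z}}{n}=0$. Finally, $\nabla_{\bar z}w=0$ gives $n_{z\bar z}=-\ip{w}{\bar w}n$.
\end{proof}

\subsection{The seed solutions.}
We recall the structure equations from \cite{BurPP}. Write $z=x+iy$, scale $Y$ so that $Y_x,Y_y$
are orthonormal, and let $N$ be the null vector perpendicular to $Y_x,Y_y,n$ with $\ip{Y}{N}=-1$.
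Then there are complex functions $\kappa,c$ for which
\begin{equation}\label{eq:structure}
\begin{aligned}
Y_{zz}&=-\tfrac12cY+\kappa n, & N_z&=-2|\kappa|^2Y_z-cY_{\bar z}+2\kappa_{\bar z}n,\\
Y_{z\bar z}&=-|\kappa|^2Y+\tfrac12N, & n_z&=2\kappa_{\bar z}Y-2\kappa Y_{\bar z}.
\end{aligned}
\end{equation}
Conversely, this system is integrable, and defines a Willmore surface, whenever
\begin{equation}\label{eq:gauss}
\tfrac12c_{\bar z}=3\kappa\bar\kappa_z+\bar\kappa\kappa_z,\qquad
\kappa_{\bar z\bar z}+\tfrac12\bar c\kappa=0.
\end{equation}

For small $\e\geq0$ let $k(x)$ be the solution of
\[
k''+\tfrac12k(k^2+\e^2)=0,\qquad k(0)=0,\quad k'(0)=\sqrt{1-\e^4/4}.
\]
It satisfies $k'^2+\frac14(k^2+\e^2)^2=1$, so it is periodic, with a period $L$ which is continuous
in $\e$. Substitution shows that
\[
\kappa=\tfrac14(k+i\e),\qquad c=k\kappa
\]
solve \eqref{eq:gauss}. For $\e>0$ these are the Hopf cylinders of \cite{Pin}.

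The pair $(\lambda^{-1}\kappa,c)$ also solves \eqref{eq:gauss} when $|\lambda|=1$. Let
$F^0(z,\lambda)$ carry $(e_0,e_1,e_2,e_3,e_\infty)$ to the corresponding frame $(Y,Y_x,Y_y,n,N)$,
with $F^0(0,\lambda)=I$. Its Maurer--Cartan form $\alpha^0_\lambda$ has the shape \eqref{eq:loop},
with $w$ equal to
\[
w^0(x)=\tfrac14k'e_0-\kappa(e_1+ie_2)\in\Pi^0=\Sp\{e_0,e_1+ie_2\}.
\]
So $F^0$ extends holomorphically to $\lambda\in\Ct$, and is real and twisted. We call it the
\emph{seed}.

When $\e=0$ and $\lambda=1$ the surface is the cylinder
\begin{equation}\label{eq:cylinder}
f^0(x,y)=k(x)e_1+ye_2+\Bigl(\int_0^x\tfrac12k^2\Bigr)e_3.
\end{equation}
Indeed, the profile curve has unit speed, and curvature $k$ with respect to the normal
$k'e_3-\frac12k^2e_1$. Hence $f^0$ has $\kappa=k/4$, $c=k^2/4$ and the correct frame at $z=0$. Let
$\beta>0$ be the mean value of $\frac12k^2$. The $e_3$-component of $f^0$ is strictly increasing
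and differs from $\beta x$ by a periodic function. Therefore $f^0$ is an embedding and, for some
$C>0$,
\begin{equation}\label{eq:lipschitz}
|f^0(z)-f^0(z')|\geq C|z-z'|\quad\text{for all }z,z'\in\C.
\end{equation}
Its conformal Gauss map $n^0$ has $\ip{n^0}{e_1}=-\frac12k^2+\frac12k\cdot k=0$. The values of $n^0$
span $e_1^\perp$, because at $z=0$ the vectors $n^0,2n^0_x,2n^0_{xy},2n^0_{xyy}$ equal
$e_3,e_0,e_2,e_\infty$.

\section{The spectral data.}

\subsection{Polynomial Killing fields of the seed.}
Set $\xi(x)=\alpha^0_\lambda(\partial/\partial y)$ and $\xi=\xi(0)$. Since $\alpha^0_\lambda$ is
independent of $y$,
\[
F^0(x+iy)=\exp(y\xi)F^0(x),\qquad \xi(x)=\Ad F^0(x)^{-1}\cdot\xi,
\]
so $\xi(x)$ is a polynomial Killing field. From \eqref{eq:structure} we read off
$\xi=e_2\wedge U+e_3\wedge W$, where
\[
U=e_\infty-\tfrac18\e^2e_0,\qquad
W=\tfrac12\sin t\,(k'(0)e_0+\e e_2)+\tfrac12\e\cos t\,e_1.
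\]
Here $\ip{U}{U}=\ip{W}{W}=\e^2/4$, so $-\frac12\Tr\xi^2=\e^2/2$. The Gram determinant of
$e_2,U,e_3,W$ is $\frac1{16}\e^4-\frac14\sin^2t$. Therefore $\xi$ has eigenvalues $0$,
$\pm i\eta(\lambda)$, $\pm i\eta(-\lambda)$, where
\begin{equation}\label{eq:X0}
\eta(\lambda)^2=\tfrac14\e^2+\tfrac12\sin t.
\end{equation}
When these are distinct we write $\C^5=V_0\oplus V_+\oplus V_-$ for the corresponding orthogonal
splitting into a line and two planes. The components of $\xi$ on $V_\pm$ are
\begin{equation}\label{eq:A}
A_\pm=\tfrac12\xi\mp\frac{\xi^3+\frac14\e^2\xi}{\sin t}.
\end{equation}

\begin{lem}\label{lem:A}
$A_\pm$ are real Laurent polynomials in $\lambda$, continuous in $\e$, and
\[
A_+A_-=A_-A_+=0,\quad A_\pm^3=-\eta(\pm\lambda)^2A_\pm,\quad
\Tr A_\pm^2=-2\eta(\pm\lambda)^2,\quad A_-(-\lambda)=\tau A_+(\lambda).
\]
When $\e=0$,
\begin{equation}\label{eq:Aflat}
A_\pm=\tfrac12(e_2\mp e_3)\wedge(e_\infty\mp\tfrac12\sin t\,e_0).
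\end{equation}
\end{lem}
\begin{proof}
At the two simple zeroes $\lambda=\pm1$ of $\sin t$ the vectors $e_2,U$ are perpendicular to
$e_3,W$, whence $\xi^3=-\frac14\e^2\xi$ there. So \eqref{eq:A} has no poles in $\Ct$. The
identities hold for generic $\lambda$, hence for all. When $\e=0$, and $b=\frac12\sin t$, we have
$\xi=e_2\wedge e_\infty+b\,e_3\wedge e_0$ and $\xi^3=b\,e_3\wedge e_\infty+b^2e_2\wedge e_0$,
which gives \eqref{eq:Aflat}.
\end{proof}
In particular, for $\e=0$ and $\lambda=1$ the fields $A_\pm$ generate the translations along
$\frac12(e_2\mp e_3)$.

\subsection{The monodromy of the seed.}
Let $X_0$ be the elliptic curve \eqref{eq:X0}. It is branched over $0$, $\infty$ and two points of
the unit circle near $\pm1$. The word \emph{odd} will refer to the involution
$\iota(\lambda,\eta)=(\lambda,-\eta)$, and \emph{real} to the involution
$(\lambda,\eta)\mapsto(1/\bar\lambda,\bar\eta)$. The two arcs of the unit circle between the branch
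points lift to a basis of $H_1(X_0,\Z)$: the \emph{upper cycle}, on which $\eta$ is real, and the
\emph{lower cycle}, on which it is imaginary.

The monodromy $M(\lambda)=F^0(L,\lambda)$ satisfies $F^0(x+L)=MF^0(x)$ and commutes with $\xi$. Let
$\mu$ be its eigenvalue on the $i\eta$-eigenline of $\xi$. Being locally bounded, $\mu$ is
holomorphic on the part of $X_0$ over $\Ct$. Since $M\in SO(5,\C)$ we have $\iota^*\mu=1/\mu$, and
$M$ acts trivially on $V_0$. Define $\Theta_0=d\log\mu/iL$.

\begin{lem}\label{lem:monodromy}
The following hold for small $\e$, with all objects continuous in $\e$.
\begin{enumerate}
\item $\Theta_0=b\,dt/\eta$ for some $b\in\Sp_\R\{1,\sin t,\cos t\}$. Its period over the lower
cycle is zero and its period over the upper cycle is not.
\item There is a real holomorphic function $q$, defined on fixed neighbourhoods of
$\lambda=\pm1$, for which
\[
\Theta_0=d(q\eta),\qquad M=\exp L\bigl(q(\lambda)A_++q(-\lambda)A_-\bigr).
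\]
\item When $\e=0$ we have $q(\pm1)=\mp\beta$ and, for some $0<\sigma<1$,
\[
\Theta_0=-\beta\,(1+\sigma^{-1}\sin t)\frac{dt}{4\eta}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Gronwall's inequality gives $|\log|\mu||\leq C(|\lambda|+|\lambda|^{-1})$, so $\Theta_0$ has poles
of order at most three over $0$ and $\infty$. An odd differential has even order at a branch point,
so these are at most double poles. On the upper cycle conjugation exchanges the
$\pm i\eta$-eigenlines, so $|\mu|=1$ there and $\Theta_0$ is real. This gives the form in (a). The
period over the lower cycle is imaginary and lies in $(2\pi/L)\Z$, so it vanishes.

For $\e=0$ equation \eqref{eq:cylinder} shows that $M(1)$ is the translation
$\exp L\beta(A_--A_+)$. Hence all eigenvalues of $M$ are near $1$ when $\e$ is small and $\lambda$ is
near $\pm1$. The principal branch of $\log\mu$ is odd there, so $q=\log\mu/iL\eta$ is holomorphic in
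$\lambda$. The formula for $M$ holds on each eigenspace for generic $\lambda$, hence everywhere.
This proves (b), and comparison with $M(1)$ gives $q(\pm1)=\mp\beta$.

Still with $\e=0$, let $\sigma\in(0,1)$ be the mean of $-\sin t$ over $[\pi,2\pi]$ for the weight
$|\sin t|^{-1/2}$. The vanishing lower period makes $\Theta_0$ a linear combination of
$(\sigma+\sin t)dt/\eta$ and $d\eta=\cos t\,dt/4\eta$. The coefficients are fixed by the values
$\Theta_0/d\eta=q(\pm1)$ at $\lambda=\pm1$, and this gives (c). By (c) the upper period is non-zero
for $\e=0$, and therefore for small $\e$.
\end{proof}

\subsection{The spectral curve.}\label{sec:curve}
Fix an integer $d\geq1$ and points $\hat\lambda_j=e^{i\hat t_j}$, with
$0<\hat t_1<\dots<\hat t_d<\pi/2$. About these choose small disjoint closed discs $D_j$ in the upper
half plane, each preserved by $\lambda\mapsto1/\bar\lambda$.

\begin{defn}
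By \emph{spectral data} we mean numbers $s_+,s_-,\delta_1,\dots,\delta_d\geq0$ close to zero,
together with unimodular numbers $\lambda_j$ close to $\hat\lambda_j$. We write $s=(s_+,s_-)$. The
data determine $\e\geq 0$, and a point $\lambda_0=e^{it_0}$ near $1$, by
\[
\e^2=2(s_+^2+s_-^2),\qquad\sin t_0=s_+^2-s_-^2,
\]
so that $\eta(\pm\lambda_0)^2=s_\pm^2$. We set
\[
a_j=e^{-\delta_j}\lambda_j,\quad a_j^*=e^{\delta_j}\lambda_j,\quad
\Delta_j=(\lambda-a_j)(\lambda-a_j^*),\quad\Delta=\Delta_1\cdots\Delta_d.
\]
The \emph{spectral curve} $X$ is the Riemann surface of $\eta\sqrt\Delta$.
\end{defn}
When every $\delta_j>0$ the curve $X$ has genus $d+1$. Away from the radial \emph{slits}
$[a_j,a_j^*]$ we take $\sqrt{\Delta_j}\sim\lambda$ at infinity, and so identify $X$ with $X_0$ there.

Over each $D_j$ we use the branch of $\eta$ which is positive on the unit circle. There we also fix
a real branch $p$ of $\log\mu/iL$, continuous in $\e$, and put $J=A_+/\eta$. Thus $M=\exp(LpJ)$ on
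$V_0\oplus V_+$.

Let $\caW$ be the real vector space of differentials
\begin{equation}\label{eq:Theta}
\Theta=\Bigl(b+\sum_{j=1}^di\gamma_j\frac{\lambda+\lambda_j}{\lambda-\lambda_j}\Bigr)
\frac{\prod_j(\lambda-\lambda_j)}{\sqrt\Delta}\,\frac{dt}{\eta},\qquad
b\in\Sp_\R\{1,\sin t,\cos t\},\ \gamma_j\in\R,
\end{equation}
whose periods over the lower cycle and over each $\partial D_j$ vanish. The differentials
\eqref{eq:Theta} are odd and real, so these $d+1$ periods are imaginary. When all $\delta_j=0$ the
conditions are independent: they say that $\gamma_j=0$ and $\Theta\in\Sp_\R\{\Theta_0,d\eta\}$.
Hence $\caW$ is a plane, varying continuously with the data. It will serve as the domain of our
surface.

\begin{lem}\label{lem:linear}
For each $\Theta\in\caW$ there is a unique real number $x$, and a unique real function $\psi$
holomorphic on the complement of the slits in $\Ci$, for which
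\begin{equation}\label{eq:psi}
\Theta=x\Theta_0+d(\psi\eta).
\end{equation}
Further, there are unique real numbers $\theta_j$ and holomorphic functions $v_j$ on $D_j$ for which
\begin{equation}\label{eq:theta}
\psi\eta+xp=\theta_j+v_j\sqrt{\Delta_j}.
\end{equation}
All of these are linear in $\Theta$. They are continuous in the data, and smooth in
$a=(a_1,\dots,a_d)$ where all $\delta_j>0$.
\end{lem}
\begin{proof}
Neither $\Theta$ nor $\Theta_0$ has a residue, or a period around a slit or the lower cycle. By
lemma \ref{lem:monodromy}(a) there is exactly one $x$ for which $\Theta-x\Theta_0$ is exact on the
slit curve. Its unique odd primitive has at most simple poles over $0,\infty$, so it has the form
$\psi\eta$.

When $\delta_j>0$ the double cover of $D_j$ defined by $\sqrt{\Delta_j}$ is an annulus, on which
$\Theta$ is holomorphic, odd and exact. Its odd primitive there is $v_j\sqrt{\Delta_j}$, and this
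differs from $\psi\eta+xp$ by a constant. When $\delta_j=0$ equation \eqref{eq:theta} just says that
$\theta_j$ is the value of the left hand side at $\lambda_j$. Reality follows from uniqueness. The
dependence on the data follows from \eqref{eq:psi} and the formula
$2\pi i\theta_j=\oint_{\partial D_j}(\psi\eta+xp)\,d\lambda/\sqrt{\Delta_j}$.
\end{proof}

We define some more linear functions on $\caW$ by
\begin{equation}\label{eq:coords}
z=x+i\psi(0),\qquad u_\pm=\psi(\pm\lambda_0)+xq(\pm\lambda_0),\qquad\theta_0=2\pi x/L.
\end{equation}
When $s=0$ and all $\delta_j=0$ the function $\psi$ is a real constant $y$, and
\begin{equation}\label{eq:limit}
z=x+iy,\qquad u_\pm=y\mp\beta x,\qquad\theta_j=\eta(\lambda_j)y+p(\lambda_j)x\quad(j\geq1).
\end{equation}
So for all our data $z$ identifies $\caW$ with $\C$, although $x$ need no longer be its real part.
Likewise $(u_+,u_-)$ and $(\theta_0,\theta_1)$ are coordinate systems on $\caW$. The \emph{frequency
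vectors} $K_\pm\in\R^{d+1}$ are defined by
\[
\theta=(\theta_0,\dots,\theta_d)=u_+K_++u_-K_-.
\]

\subsection{Double periodicity.}\label{sec:double}
We say the spectral data are \emph{periodic} when
\begin{equation}\label{eq:periodic}
s_\pm>0,\qquad K_\pm\in s_\pm\Z^{d+1}.
\end{equation}
Notice that we require integrality and not merely rationality. To achieve this we first show that
the frequencies move freely when $s=0$. Write $\hat a(\delta)$ for the value of $a$ given by
$\lambda_j=\hat\lambda_j$ and $\delta_j=\delta$.

\begin{prop}\label{prop:rank}
Let $s=0$. If the $\hat t_j$ are small enough then, for all sufficiently small $\delta>0$, the map
\[
P:\C^d\times\R^2\to\R^{2d+2};\qquad P(a,r_+,r_-)=(K_+/r_+,\,K_-/r_-),
\]
defined near $(\hat a(\delta),1,1)$, has invertible derivative at that point.
\end{prop}
\begin{proof}
Let $\Theta_\pm\in\caW$ be determined by $u_\pm(\Theta_\pm)=1/r_\pm$ and $u_\mp(\Theta_\pm)=0$, so that
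$P=(\theta(\Theta_+),\theta(\Theta_-))$. As $s=0$ we have $\lambda_0=1$ and $\eta(\pm1)=0$. By
\eqref{eq:psi} and lemma \ref{lem:monodromy}(b), $u_\pm(\Theta)$ is then the value of $\Theta/d\eta$ at
$\lambda=\pm1$. Therefore
\[
\Theta_\pm=\frac{(\lambda\pm1)B_\pm\,d\lambda}{\lambda^2\eta\sqrt\Delta}
\]
for polynomials $B_\pm$ of degree at most $d+1$. We claim that at $(\hat a(\delta),1,1)$
\begin{equation}\label{eq:claim}
B_+,B_-\text{ are coprime of degree }d+1,\qquad
\caR=\sum_{B_+(\zeta)=0}\Res_\zeta\frac{\Delta\,d\lambda}{B_+B_-}\neq0.
\end{equation}

Assume this for the moment, and let a dot denote differentiation along a vector in the kernel of
$dP$. Then $x(\Theta_\pm)$ and all $\theta_j(\Theta_\pm)$ are stationary. Let $\psi_\pm$ correspond to
$\Theta_\pm$ in \eqref{eq:psi}. Differentiating \eqref{eq:theta} shows that $\dot\psi_\pm\sqrt\Delta$ is
holomorphic in each $D_j$, so it is a polynomial of degree at most $d$. It vanishes at $\mp1$, because
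$u_\mp(\Theta_\pm)=0$ identically. Thus
\[
\dot\psi_\pm=(\lambda\pm1)Q_\pm/\sqrt\Delta,\qquad\deg Q_\pm\leq d-1.
\]
Next, \eqref{eq:psi} gives $\dot\Theta_\pm=d(\dot\psi_\pm\eta)$. At any root $\zeta$ of $\Delta$ we compare
the coefficients of $(\lambda-\zeta)^{-3/2}$ to obtain
\begin{equation}\label{eq:velocity}
\zeta^2\eta(\zeta)^2Q_\pm(\zeta)=-\dot\zeta\,B_\pm(\zeta).
\end{equation}
So $Q_+B_--Q_-B_+$ vanishes at all $2d$ roots of $\Delta$. Its degree is at most $2d$, whence for some
constant $C$
\[
\frac{Q_+}{B_+}-\frac{Q_-}{B_-}=\frac{C\Delta}{B_+B_-}.
\]
Sum the residues over the roots of $B_+$. Since $\deg Q_+\leq\deg B_+-2$ the result is $0=C\caR$, so
$C=0$. Now $B_\pm$ divides $Q_\pm$, which forces $Q_\pm=0$. By \eqref{eq:velocity} and coprimality
$\dot a=0$. Finally $\dot r_\pm=0$, since $K_\pm\neq0$ by \eqref{eq:limit}.

It remains to prove \eqref{eq:claim}. As $\delta\to0$, equation \eqref{eq:limit} and lemma
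\ref{lem:monodromy}(c) show that $\Theta_\pm$ tends to
\[
\Theta^0_\pm=\tfrac12(d\eta\mp\beta^{-1}\Theta_0)
=\bigl(\cos t\pm(1+\sigma^{-1}\sin t)\bigr)\frac{dt}{8\eta}
=\frac{(\lambda\pm1)B^0_\pm\,d\lambda}{\lambda^2\eta},
\]
and $B_\pm$ tends to $B_\pm^0\prod_j(\lambda-\hat\lambda_j)$. In terms of $T=\tan(t/2)$ the linear
polynomials $B_+^0$ and $B_-^0$ vanish at $T=-\sigma$ and $T=-1/\sigma$ respectively. These are distinct
points of the open lower semicircle. Moreover
\[
\Phi=\frac{\Theta^0_+}{\Theta^0_-}=-\frac{\sigma+T}{T(1+\sigma T)},
\]
and $d\log|\Phi|/dT<0$ for $T>0$. So $\Phi'=d\Phi/d\lambda$ is non-zero at each $\hat\lambda_j$.

For small $\delta$ the polynomial $B_\pm$ has one root near that of $B^0_\pm$ and one root $\zeta_j^\pm$
near each $\hat\lambda_j$. On $D_j$ write
$\Theta_\pm=(\lambda-\zeta_j^\pm)h_\pm\,d\lambda/\sqrt{\Delta_j}$, so that
$h_\pm\to\Theta^0_\pm/d\lambda$. Let $o=(a_j^*+a_j)/2$ and $l=(a_j^*-a_j)/2$. Shrinking $\partial D_j$
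onto the slit turns the period condition into
\[
\int_0^\pi(o+l\cos\vartheta-\zeta_j^\pm)\,h_\pm(o+l\cos\vartheta)\,d\vartheta=0.
\]
Hence $\zeta_j^\pm=o+\frac12l^2(h_\pm'/h_\pm)(o)+O(l^4)$, and consequently
\[
\frac{\zeta_j^+-\zeta_j^-}{l^2}\to\frac{\Phi'}{2\Phi}(\hat\lambda_j)\neq0,\qquad
\frac{\Delta_j(\zeta_j^+)}{l^2}\to-1.
\]
This proves the first half of \eqref{eq:claim}. It also shows that
\[
\lim_{\delta\to0}\caR=\caR^0-\sum_{j=1}^d\frac{2\Phi}{\Phi'B^0_+B^0_-}(\hat\lambda_j),
\]
where $\caR^0\neq0$ is the residue of $d\lambda/B^0_+B^0_-$ at the root of $B^0_+$. Since $\Phi$ has a
pole at $\lambda=1$, while $B^0_\pm(1)\neq0$, each summand tends to zero as $\hat\lambda_j\to1$. So the
limit is non-zero when the $\hat t_j$ are small.
\end{proof}

From now on the $\hat\lambda_j$ are fixed so that this proposition applies.

\begin{prop}\label{prop:periodic}
For each sufficiently small $\delta>0$ there are periodic spectral data $(s,a)$ arbitrarily close to
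$(0,\hat a(\delta))$.
\end{prop}
\begin{proof}
Take any small closed ball about $(\hat a(\delta),1,1)$ on which $P$ is a diffeomorphism. For a large
integer $\ell$ define $P_\ell$ by the same formula as $P$, but with $K_\pm$ evaluated at
$s_\pm=r_\pm/\ell$. These maps are continuous and converge uniformly to $P$. By invariance of the
Brouwer degree their images contain a fixed open set for all large $\ell$. That set meets
$\ell^{-1}\Z^{2d+2}$ for all large $\ell$, and any preimage of such a point satisfies
\eqref{eq:periodic}.
\end{proof}

\section{The reconstruction of embedded tori.}

\subsection{Dressing the seed.}\label{sec:dress}
When $\e=0$ equation \eqref{eq:Aflat} shows that $e_1\in V_0$ and $(e_2-e_3)/\sqrt2\in V_+$. For small
$\e$ and $\lambda\in D_j$ we project these two vectors onto $V_0$ and $V_+$ respectively, normalise
them, and let $R(\lambda)$ be their wedge product. Then $R$ is real and holomorphic, it annihilates
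$V_-$, and
\begin{equation}\label{eq:rotate}
\Ad\exp(\phi R)\cdot J=\cos\phi\,J+\sin\phi\,[R,J].
\end{equation}

For $\theta\in\T^{d+1}$ and $x=L\theta_0/2\pi$ set
\[
R_j(\theta,\lambda)=\Ad\bigl(F^0(x,\lambda)^{-1}\exp((xp-\theta_j)J)\bigr)\cdot R,\qquad
\phi_j(\lambda)=\frac1{2i}\log\Bigl(e^{\delta_j}\frac{\lambda-a_j}{\lambda-a_j^*}\Bigr).
\]
The first is well defined on $\T^{d+1}$, since $M^{-1}\exp(LpJ)$ is the identity on $V_0\oplus V_+$ and
so commutes with $J$ and $R$. In the second we use the principal logarithm, so that $\phi_j$ is real
and holomorphic off the slit. On $\part D_j$ we have
\[
\phi_j=\delta_jc_j+O(\delta_j^2),\qquad
c_j(\lambda)=\frac{\lambda+\lambda_j}{2i(\lambda-\lambda_j)}.
\]
Define $g=\exp(\phi_jR_j)$ on $\partial D_j$, and extend $g$ to the circles $-\partial D_j$ by
requiring it to be twisted. Let $E\subset\Ci$ be the complement of the interiors of all the discs
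$\pm D_j$.

\begin{lem}\label{lem:factor}
For small $\delta_j$ there is a real twisted map $\chi(\theta,\cdot):E\to SO(5,\C)$, continuous on $E$
and holomorphic in its interior, for which $g\chi$ extends holomorphically into each disc. It is smooth
in $\theta$, and in every $C^r(\T^{d+1})$ it is continuous in the data and equal to
$I+O(\max\delta_j)$. When all $\delta_j=\delta$,
\begin{equation}\label{eq:first}
\chi=I-\delta\sum_j\bigl(c_j(\lambda)R_j(\theta,\lambda_j)+c_j(-\lambda)\tau R_j(\theta,\lambda_j)\bigr)
+\delta C(\theta)+O(\delta^2)
\end{equation}
in the same norms, where $C(\theta)e_3=0$.
\end{lem}
This is proved in appendix \ref{app:factor}.

Choose \emph{phases} $\omega=(0,\omega_1,\dots,\omega_d)\in\{0\}\times\T^d$. For $\lambda\in E\cap\Ct$
we define a function on $\caW\simeq\C$ by
\begin{equation}\label{eq:F}
F=\tilde F\,\chi(\theta+\omega,\lambda),\qquad
\tilde F=\exp\bigl(\psi(\lambda)A_++\psi(-\lambda)A_-\bigr)F^0(x,\lambda).
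\end{equation}
By lemma \ref{lem:A} it is real and twisted.

\begin{prop}\label{prop:dress}
The form $F^{-1}dF$ extends holomorphically to all $\lambda\in\Ct$ and has the shape \eqref{eq:loop},
with $w=\chi(\theta+\omega,0)^{-1}w^0(x)$.
\end{prop}
\begin{proof}
On $D_j$ the function
\[
S=\exp(\psi(-\lambda)A_-)\exp\bigl((\theta_j+\omega_j-xp)J\bigr)F^0(x,\lambda)
\]
is holomorphic. Since $A_-$ commutes with $J$ and $R$ we have
$g(\theta+\omega)=S^{-1}\exp(\phi_jR)S$ on $\partial D_j$. Also, \eqref{eq:theta} gives
$\exp(\omega_jJ)\tilde F=\exp(v_j\sqrt{\Delta_j}J)S$. Therefore
\begin{equation}\label{eq:inside}
\exp(\phi_jR)\exp(\omega_jJ)F=
\exp\bigl(v_j\sqrt{\Delta_j}\,\Ad\exp(\phi_jR)\cdot J\bigr)\,S\,(g\chi).
\end{equation}
Now $e^{i\phi_j}\sqrt{\Delta_j}=e^{\delta_j/2}(\lambda-a_j)$ and
$e^{-i\phi_j}\sqrt{\Delta_j}=e^{-\delta_j/2}(\lambda-a_j^*)$. By \eqref{eq:rotate} the right hand side of
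\eqref{eq:inside} is therefore holomorphic throughout $D_j$, with values in $SO(5,\C)$. The factor
multiplying $F$ on the left does not depend on $z$. Hence $F^{-1}dF$ extends across $D_j$ and, being
twisted, across $-D_j$.

Next we examine $\lambda=0$. Let $A_\pm(x)$ be given by \eqref{eq:A} with $\xi(x)$ in place of $\xi$.
Then
\[
\tilde F^{-1}d\tilde F=\alpha^0_\lambda(\partial/\partial x)\,dx
+A_+(x)\,d\psi(\lambda)+A_-(x)\,d\psi(-\lambda).
\]
We have $A_+(x)+A_-(x)=\xi(x)=i\lambda^{-1}e_3\wedge w^0+O(1)$. As $w^0$ is null,
$(e_3\wedge w^0)^3=0$, so $\xi(x)^3=O(\lambda^{-2})$ and $A_+(x)-A_-(x)=O(\lambda^{-1})$. Since
$\psi(\lambda)-\psi(-\lambda)=O(\lambda)$,
\[
\tilde F^{-1}d\tilde F=\lambda^{-1}(e_3\wedge w^0)(dx+i\,d\psi(0))+O(1)
=\lambda^{-1}(e_3\wedge w^0)\,dz+O(1).
\]
The matrix $\chi(\theta,0)$ is $\tau$-invariant and close to $I$, so it fixes $e_3$. Thus $F^{-1}dF$ has
principal part $\lambda^{-1}(e_3\wedge w)dz$ at $0$, and reality determines its principal part at
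$\infty$. The remainder is constant in $\lambda$, real and $\tau$-invariant.
\end{proof}

We apply lemma \ref{lem:willmore} at $\lambda_0$, using $\Pi(\theta)=\chi(\theta,0)^{-1}\Pi^0$. From here
on $A_\pm$ will mean $A_\pm(\lambda_0)$. By lemma \ref{lem:monodromy}(b) the matrix
\[
G(\theta_0)=\exp\bigl(-xq(\lambda_0)A_+-xq(-\lambda_0)A_-\bigr)F^0(x,\lambda_0)
\]
is a function on $\T$. The resulting surface and its conformal Gauss map are therefore
\begin{equation}\label{eq:f}
f_\omega=\exp(u_+A_++u_-A_-)\gamma(\theta+\omega),\qquad
n_\omega=\exp(u_+A_++u_-A_-)\nu(\theta+\omega),
\end{equation}
where
\[
\gamma=G\chi(\cdot,\lambda_0)(\Pi\cap\bar\Pi):\T^{d+1}\to S^3,\qquad
\nu=G\chi(\cdot,\lambda_0)e_3:\T^{d+1}\to\R^{4,1}.
\]
These two maps are continuous in the data in every $C^r$ norm. When $s=0$ and all $\delta_j=0$ they
depend only on $\theta_0$, and $f_\omega=f^0$.

\subsection{Embeddedness.}
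For periodic data let $\Gamma\subset\caW$ be the lattice on which $s_\pm u_\pm\in2\pi\Z$.

\begin{prop}\label{prop:embedded}
Suppose the data are periodic, and that $s$, the $\delta_j$ and the $\lambda_j-\hat\lambda_j$ are all
sufficiently small. Then every $f_\omega$ descends to a conformal Willmore embedding
$\C/\Gamma\to S^3$.
\end{prop}
\begin{proof}
By lemma \ref{lem:A} the fields $A_\pm$ generate rotations, with angular speeds $s_\pm$, of two
perpendicular spacelike planes. So $\exp(u_+A_++u_-A_-)$ is an action of $\R^2/\Gamma$ on $S^3$ which is
M\"obius conjugate to the action of the diagonal torus of $U(2)$. By \eqref{eq:periodic}, $\theta$ maps
$\Gamma$ into $2\pi\Z^{d+1}$. Hence $f_\omega$ is $\Gamma$-periodic.

Define
\[
\Psi:\R^2\times[-2,2]\to S^3;\qquad\Psi(u_+,u_-,h)=\exp(u_+A_++u_-A_-)\cdot(he_1),
\]
where $he_1\in\R^3\subset S^3$. When $s=0$ this is the linear isomorphism
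\[
\Psi_0=he_1+\tfrac12u_+(e_2-e_3)+\tfrac12u_-(e_2+e_3)
\]
onto a slab. The slab contains the image of $f^0$ in its interior, because $|k|\leq\sqrt2$. For small $s$
the segment $\{he_1:|h|\leq2\}$ therefore meets only two dimensional orbits, and meets them
transversely. The torus acts freely on the union of these orbits, which fibres over an interval. The
segment projects strictly monotonically to that interval. It follows that $\Psi$ induces an embedding
of $(\R^2/\Gamma)\times[-2,2]$.

Since $\Psi\to\Psi_0$ smoothly on compact sets, we may write $\gamma=\Psi\circ\tilde\gamma$, where
$\tilde\gamma:\T^{d+1}\to\R^2\times(-2,2)$ is $C^1$-close to its limit $\tilde\gamma^0(\theta_0)$ at $s=0$,
$\delta_j=0$. Then
\[
f_\omega=\Psi\circ\tilde f,\qquad\tilde f=(u_+,u_-,0)+\tilde\gamma(\theta+\omega),
\]
and $\tilde f$ commutes with translation by $\Gamma$. So it suffices to prove that $\tilde f$ is an
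injective immersion of $\caW$.

Use $x$ and $y=\frac12(u_++u_-)$ as coordinates on $\caW$. By \eqref{eq:limit} there is a linear map
$\Lambda$ of $\R^3$, close to the identity, with $\Lambda(u_+,u_-,h)=(y-\beta x,y+\beta x,h)$. We have
\[
\Lambda\tilde f-\Psi_0^{-1}f^0(L_0x/L,y)=
\Lambda\tilde\gamma(\theta+\omega)-\tilde\gamma^0(\theta_0)+(1-L_0/L)(-\beta x,\beta x,0),
\]
where $L_0$ is the value of $L$ at $\e=0$. The derivative of the right hand side is small, uniformly on
$\caW$ and in $\omega$. By \eqref{eq:lipschitz}, $\tilde f$ is bi-Lipschitz onto its image. Hence
$f_\omega$ is an embedding, and it is conformal and Willmore by proposition \ref{prop:dress} and lemma
\ref{lem:willmore}.
\end{proof}

\subsection{Symmetries and deformations.}
We must still check that the phases really change the surface. For $0\leq j\leq d$ put
\[
n_{\omega,j}=\exp(u_+A_++u_-A_-)\frac{\partial\nu}{\partial\theta_j}(\theta+\omega).
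\]

\begin{lem}\label{lem:independent}
For each sufficiently small $\delta>0$ the following hold for all data near $(0,\hat a(\delta))$ and
all $\omega$.
\begin{enumerate}
\item If $\sum_{j=0}^db_jn_{\omega,j}=Zn_\omega$, with constants $b_j\in\R$ and $Z\in\so(4,1)$, then all
$b_j=0$ and $Z=0$.
\item The values of $n_\omega$ span $\R^{4,1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Each part asserts the linear independence of finitely many functions, and we prove this on the disc
$|z|\leq1$. Independence there is an open condition and $\omega$ ranges over a compact set. So it is
enough to take the data $(0,\hat a(\delta))$, rescale the functions, and show that their limits as
$\delta\to0$ are independent.

On $\theta_0=0$ we have $G=I$ and
$R_j=e_1\wedge\exp(-\theta_jJ)(e_2-e_3)/\sqrt2$. By \eqref{eq:Aflat} the vector $J(e_2-e_3)$ is
perpendicular to $e_3$, so
\[
R_je_3=-(\tau R_j)e_3=\tfrac1{\sqrt2}\cos\theta_j\,e_1.
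\]
Also $c_j(1)-c_j(-1)=1/\sin\hat t_j$. Therefore \eqref{eq:first} gives
\begin{equation}\label{eq:oscillate}
\ip{\nu}{e_1}=-\delta\sum_{j=1}^d\frac{\cos\theta_j}{\sqrt2\sin\hat t_j}+O(\delta^2)
\qquad\text{on }\theta_0=0.
\end{equation}
Since $A_\pm e_1=0$, the exponential factor in \eqref{eq:f} does not affect $e_1$-components. On the line
$x=0$ we have $\theta_j\to\eta(\hat\lambda_j)y$, and the numbers
$\eta(\hat\lambda_j)=(\frac12\sin\hat t_j)^{1/2}$ are distinct and positive. On the same line $n^0=e_3$.

For (a), the functions $Zn_\omega$, $n_{\omega,0}$ and $\delta^{-1}n_{\omega,j}$ $(j\geq1)$ all converge.
The first two have limits $Zn^0$ and $\frac{L}{2\pi}(n^0_x-\beta(A_--A_+)n^0)$. Given a linear relation
among the limits, take its $e_1$-component along $x=0$. The first limit contributes a constant and the
second contributes zero. By \eqref{eq:oscillate} the others contribute non-zero multiples of
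$\sin(\eta(\hat\lambda_j)y+\omega_j)$, so their coefficients vanish.

What remains is a relation $b\,n^0_x=Z'n^0$ with $Z'\in\so(4,1)$. If $b\neq0$ then
$\ip{n^0_z}{n^0_{\bar z}}=k^2/8$ would be independent of $x$, which it is not. So $b=0$ and $Z'$
annihilates $e_1^\perp$. Being skew, $Z'$ must be zero.

For (b), the four components of $n_\omega$ in $e_1^\perp$ tend to independent functions which are
constant on $x=0$. The function $\delta^{-1}\ip{n_\omega}{e_1}$ also converges, and by
\eqref{eq:oscillate} its limit is not constant on $x=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Take $d=m+2$ and fix a small $\delta>0$. By proposition \ref{prop:periodic} there are periodic data so
close to $(0,\hat a(\delta))$ that both proposition \ref{prop:embedded} and lemma \ref{lem:independent}
apply. This gives a smooth family $f_\omega$ of conformal Willmore embeddings of one torus $\C/\Gamma$.

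Suppose the image of $f_\omega$ is preserved by the group generated by $Z\in\so(4,1)$. As $f_\omega$ is a
conformal embedding, this group acts on $\C/\Gamma$ by translations along some constant vector $v$.
Then
\[
Zn_\omega=dn_\omega(v)=(u_+(v)A_++u_-(v)A_-)n_\omega+\sum_{j=0}^d\theta_j(v)n_{\omega,j}.
\]
Lemma \ref{lem:independent}(a) gives $\theta_0(v)=\theta_1(v)=0$, so $v=0$ and then $Z=0$. This proves
(a).

Suppose an open piece of $f_\omega$ has constant mean curvature in a space form. The space form is a
section $\ip{Y}{e}=-1$ of the light cone, for some $e\neq0$, and the mean curvature is
$\pm\ip{n_\omega}{e}$. This function is then constant everywhere, since solutions of
\eqref{eq:harmonic} are real analytic. By \eqref{eq:harmonic} the constant is zero, which contradicts
lemma \ref{lem:independent}(b). This proves (c).

For (b) consider the M\"obius invariant function
$\Xi_\omega(z,z')=\ip{n_\omega(z)}{n_\omega(z')}$ on $(\C/\Gamma)^2$. Suppose a variation $\dot n$ of
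$n_\omega$ leaves it stationary. Choose five points at which the values of $n_\omega$ form a basis, and
define $Z$ by $\dot n=Zn_\omega$ at these points. Then $Z$ is skew, and pairing with the basis shows that
$\dot n=Zn_\omega$ everywhere. Since $\partial n_\omega/\partial\omega_j=n_{\omega,j}$, lemma
\ref{lem:independent}(a) shows that $\omega\mapsto\Xi_\omega$ is an immersion.

The conformal and anticonformal automorphisms of $\C/\Gamma$ form a compact group $\caG$ of dimension
two. If two of our embeddings have M\"obius congruent images then their functions $\Xi_\omega$ lie in
one $\caG$-orbit. Projecting $\Xi_\omega$ onto a sufficiently large finite sum of eigenspaces of the flat
Laplacian, we embed an open subset of $\T^d$ in a finite dimensional representation of $\caG$. Compose
this with a finite set of invariant polynomials which separates orbits. The fibres of the composite
embed in $\caG$-orbits. So, by the constant rank theorem, its rank is at least $d-2=m$ at any point
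where the rank is maximal. It is therefore injective on some $m$-dimensional ball of phases, and this
ball gives the required family.

Finally, the Willmore energy of a torus is a fixed positive multiple of the integral of
$\ip{n_z}{n_{\bar z}}=\ip{w}{\bar w}$. By proposition \ref{prop:dress} this integrand is uniformly close
to $k(x)^2/8$, which has positive mean. The area of $\C/\Gamma$ is comparable with $1/s_+s_-$, and
proposition \ref{prop:periodic} allows us to take $s$ arbitrarily small.
\end{proof}

\subsection{Closing comments on moduli.}
The energy is constant along each of our families, since they consist of critical points. So the
conformal type and the energy together do not determine an embedded Willmore torus, even up to finitely
many M\"obius classes. Nor is there a universal bound on the number of its moduli.

Our tori have large energy, and so they do not bear on the conjectures of \cite{HelP} about
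\emph{minimisers} in a conformal class. We do not know the infimum of the energies of non-equivariant
embedded Willmore tori.

\appendix

\section{The factorisation.}\label{app:factor}

Here we prove lemma \ref{lem:factor}. Let $\caB$ be the Banach algebra of matrix functions on
$\partial E$ which are H\"older continuous of exponent $\frac12$. By the Plemelj--Privalov theorem on
Cauchy integrals it is the direct sum of two closed subalgebras. The first, $\caB_I$, consists of the
functions which extend holomorphically into all the discs. The second, $\caB_E$, consists of those
which extend holomorphically to $E$ and vanish at $0$. By the inverse function theorem the map
\[
\caB_I\times\caB_E\to\caB;\qquad(b_I,b_E)\mapsto(I+b_I)(I+b_E)^{-1},
\]
has an analytic inverse near $I$. Applying this inverse to $g$ we obtain $\tilde\chi=I+b_E$, for which
$g\tilde\chi$ extends into the discs with invertible values. If $\chi'$ is holomorphic on $E$ and
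$g\chi'$ also extends into the discs, then $\tilde\chi^{-1}\chi'=(g\tilde\chi)^{-1}(g\chi')$ is holomorphic
on $\Ci$, hence constant.

The symmetries follow from this uniqueness. Since $g$ is orthogonal, the inverse adjoint of $\tilde\chi$
is another solution equal to $I$ at $0$, so $\tilde\chi$ is orthogonal. Since $g$ is twisted, so is
$\tilde\chi$. Since $g$ is real,
\[
\overline{\tilde\chi(1/\bar\lambda)}=\tilde\chi(\lambda)b
\]
for a constant orthogonal matrix $b$, which is $\tau$-invariant, close to $I$, and satisfies
$b\bar b=I$. Hence $\chi=\tilde\chi\,b^{1/2}$, with the principal square root, is real, twisted and
$SO(5,\C)$-valued.

This $\chi$ is a real analytic function of $g$. On $\partial E$ the matrix $g$ is smooth in $\theta$ and
analytic in the $\delta_j$, and all its derivatives in these variables are continuous in the remaining
data. So the same is true of $\chi$.

Lastly, let all $\delta_j=\delta$ and write $\chi=I+\delta\chi_1+O(\delta^2)$. Then $c_jR_j+\chi_1$ extends
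holomorphically into $D_j$, and the twisted statement holds on $-D_j$. Therefore
\[
C=\chi_1+\sum_j\bigl(c_j(\lambda)R_j(\theta,\lambda_j)+c_j(-\lambda)\tau R_j(\theta,\lambda_j)\bigr)
\]
is holomorphic on $\Ci$, and so independent of $\lambda$. It is skew and $\tau$-invariant, whence
$Ce_3=0$. This proves \eqref{eq:first}.

\end{document}
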